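\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bE{{\mathbb E}}
\def\ri{{\mathrm i}}
\def\tr{\mathrm{tr}\,}
\def\1{{\mathbf 1}}
\def\om{\omega}
\def\la{\lambda}
\def\si{\sigma}

\begin{document}

\begin{center}
{\Large\bf On the Ruijsenaars duality for the\\[1mm]
infinite hyperbolic Sutherland gas}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We extend the duality between the hyperbolic Sutherland and the rational
Ruijsenaars-Schneider models to infinitely many particles filling the line at positive
density. The extended map linearizes Newton's equations exactly. It identifies the Gibbs
state, at every temperature and fugacity, with an explicit quotient of a Poisson gas whose
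intensity solves the thermodynamic Bethe ansatz equation. The same holds for generalized
Gibbs states. We deduce that the equilibrium time evolution has the Kolmogorov property,
and we determine the localization rate and the velocity of every eigenvector of the
infinite Lax matrix.
\end{abstract}

\section{Introduction}

In 1988, Ruijsenaars \cite{R} constructed global action-angle variables for the
hyperbolic Sutherland model
\be
H=\frac12\sum_j p_j^2+\sum_{j<m}U(x_j-x_m),\qquad
U(x):=\frac{g^2}{4\sinh^2(x/2)},\qquad g>0,
\label{H}\ee
and recognized them as the canonical variables of the rational Ruijsenaars-Schneider
model. Feh\'er and Klim\v c\'\i k \cite{FK} explained this duality by a reduction of
Kazhdan-Kostant-Sternberg type \cite{KKS}: the two models arise from two ways of solving
one moment map constraint. These results concern finitely many particles, which
eventually fly apart. Statistical mechanics deals with the infinite gas of positive
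density. That gas never disperses, it has no scattering data, and the sums entering the
definition of the angles diverge. It is therefore unclear whether the duality, and with
it the solution of the equations of motion, survives the thermodynamic limit.

The gas of hard rods shows what a good answer would look like. Place an observer at the
origin and shrink all rods to points, sliding them towards the observer. The Gibbs state
turns into a Poisson process, up to a correction near the origin. If colliding rods
exchange labels, then the points move freely, except that all of them are shifted by a rod
length whenever one passes the observer. The relation to the ideal gas underlies the
theorems of Sinai \cite{Si} and of Aizenman, Goldstein and Lebowitz \cite{AGL} on the
Kolmogorov property of the hard rod dynamics. A comparable exact description is available
for the box-ball cellular automaton \cite{FNRW,FG}.

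For smooth interactions, a gas of quasi-particles of this kind is the basic picture of
generalized hydrodynamics. Spohn \cite[Ch.~11]{Sp} (see also \cite{KKKS}) confined the
model (\ref{H}) by a $\cosh$ potential, which is explicit in the dual variables, and
arrived at the thermodynamic Bethe ansatz (TBA) equation for its free energy. For the
thermal Toda lattice, the identification of quasi-particles with localized Lax
eigenvectors was proposed in \cite{BCM}. Aggarwal \cite{A1,A2} proved that they obey an
approximate scattering relation and, at small pressure, computed their velocities.
Aggarwal and Nicoletti \cite{AN1,AN2} went on to fluctuations and to the hydrodynamic
limit. Doyon \cite{D} studied the positions of solitons in large multi-soliton solutions
of the KdV equation. We know of no earlier exact linearization of an infinite Gibbs gas
with a smooth pair interaction, and of no proof of the Kolmogorov property for such a gas.

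Here we obtain both for the model (\ref{H}), without any smallness assumption. In
Sect.~2 we pass to angles measured relative to an observer. They depend on a sign for each
quasi-particle, which declares it to be on the right or on the left. A change of finitely
many signs acts like a gauge transformation, and we call it a flip. In Sect.~3 we first
show that infinite configurations of these variables, modulo flips, parametrize Sutherland
gases and linearize their motion (Theorem 1). Our main result, Theorem 2, then says that
the infinite volume Gibbs state is the image of the measure
\be
\frac{1}{Z}\,\frac{M_n(d\om)}{\tau(\om)} .
\ee
Here $M_n$ is an ideal gas measure, its intensity $n$ solves the TBA equation, and $\tau$
is a Fredholm determinant of Cauchy type. The particle trajectories are the zeros of the
same determinant. Sect.~4 derives the Kolmogorov property and the motion of the
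quasi-particles (Theorem 3).

We take the finite duality from \cite{R,FK} and the choice of the confining potential
from \cite{Sp}. Otherwise we use only standard facts of analysis, probability and ergodic
theory.

\section{Dual variables relative to an observer}

For $N$ particles put $X:=\mathrm{diag}(e^{x_j})$ and
\be
L_{jm}:=p_j\delta_{jm}-(1-\delta_{jm})\frac{\ri g}{2\sinh((x_j-x_m)/2)},
\label{Lax}\ee
so that $H=\frac12\tr L^2$. We write
\be
\phi(\la):=\log(1+g^2/\la^2),\qquad \phi_{kl}:=\phi(\la_k-\la_l).
\ee
The function $\phi$ is positive and integrable, and its Fourier transform
$2\pi(1-e^{-g|k|})/|k|$ is positive.

The finite duality is the following statement (\cite{R}; \cite[Theorems 1, 2 and
Sect.~4]{FK}, with $x=2q$, $g=2\kappa$, $\la=\hat p$, $y=-2\hat q$). There is a
symplectomorphism $(x,p)\mapsto(\la,y)$ from $\{x_1>\dots>x_N\}\times\bR^N$, with the form
$\sum dp_j\wedge dx_j$, onto $\{\la_1>\dots>\la_N\}\times\bR^N$, with the form
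$\sum d\la_k\wedge dy_k$, such that in a suitable orthonormal basis
\be
L=\mathrm{diag}(\la_k),\qquad X_{kl}=\frac{\ri g\,u_ku_l}{\ri g+\la_k-\la_l},\qquad
u_k=\exp\Big(\frac{y_k}{2}+\frac14\sum_{l\ne k}\phi_{kl}\Big).
\ee
The flow of $H$ becomes $y_k\mapsto y_k+t\la_k$. By Cauchy's formula, the principal minors
of $X$ in this basis are
\be
\det X_I=\exp\Big(\sum_{k\in I}y_k+\frac12\sum_{k\in I,\,l\notin I}\phi_{kl}\Big).
\label{minor}\ee
Choose any signs $\si_k=\pm$, let $I:=\{k\,\vert\,\si_k=+\}$, and introduce the signed
angles
\be
\theta_k:=y_k-\frac12\sum_{l\ne k}\si_l\phi_{kl}.
\label{theta}\ee
If $\triangle$ denotes the symmetric difference, then $\det X_{I\triangle S}/\det X_I$
equals
\be
W_\om(S):=\exp\Big(-\sum_{k\in S}\si_k\theta_k
-\sum_{\{k,l\}\subset S,\ k\neq l}\si_k\si_l\phi_{kl}\Big),
\label{W}\ee
where $\om:=\{(\la_k,\theta_k,\si_k)\}$. This expression involves only the members of $S$,
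and so it makes sense for infinite $\om$.

Accordingly, a \emph{quasi-particle} is a point $\xi=(\la,\theta,\si)$ of
$E:=\bR^2\times\{\pm\}$, and its \emph{depth} is $a:=\si\theta$. A \emph{configuration} is
a set $\om=\{\xi_k\}\subset E$ with distinct $\la_k$, such that
$\om_R:=\{\xi_k\,\vert\,a_k\le R\}$ is finite for every $R$. We write $\om\pm\xi$ for the
addition or removal of a point. The letter $S$ always denotes a finite subset of $\om$.
Define
\be
\tau(\om):=\sum_S W_\om(S)\in[1,\infty].
\ee
Note that $\tau$ increases when a point is added or a depth is decreased.

The \emph{flip} $\om^S$ is obtained by replacing every $\theta_l$ by
$\theta_l+\sum_{k\in S\setminus\{l\}}\si_k\phi_{kl}$ and then reversing the signs in $S$.
For finite $\om$ this is the change of signs at fixed $y$. The interpretation of (\ref{W})
as a ratio of minors, applied to the finite configuration $S\cup S'$, gives
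$W_\om(S\triangle S')=W_\om(S)W_{\om^S}(S')$. Hence, if $\tau(\om)<\infty$,
\be
\tau(\om)=W_\om(S)\,\tau(\om^S),\qquad \sum_S\frac1{\tau(\om^S)}=1.
\label{unity}\ee
For a real function $f$, let $T_f$ act by $\theta_k\mapsto\theta_k+f(\la_k)$. It commutes
with flips. For $z=(s,t)$ we write $T_z$ when $f(\la)=t\la-s$, and we put
$\tau(\om;z):=\tau(T_z\om)$.

Let $\Omega$ consist of the configurations, finite or infinite, for which
\be
|\om_R|=O(R),\qquad \max_{\om_R}|\la_k|=O(\log R),\qquad
\max_{\om_R,\ k\neq l}\phi_{kl}=O(\log R)\qquad(R\to\infty).
\label{Omega}\ee
It is preserved by flips and by $T_z$. On $\ell^2(\om)$ consider the diagonal operators
$L:=\mathrm{diag}(\la_k)$, $\si:=\mathrm{diag}(\si_k)$ and $P_\pm:=(1\pm\si)/2$, the vector
$c$ with components $c_k:=e^{-a_k/2}$, and the matrix
\be
C_{kl}:=\frac{g\,c_kc_l}{g\,\delta_{\si_k\si_l}+\ri\si_l(\la_k-\la_l)}.
\label{C}\ee
Since $|C_{kl}|\le c_kc_le^{\phi_{kl}/2}$ for $k\ne l$, every $\om\in\Omega$ satisfies
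\be
\sum_{k,l}e^{r|\la_k|}|C_{kl}|<\infty\qquad\forall r\ge0.
\label{sum}\ee
In particular, $C$ is of trace class. The role of the dual Lax matrix will be played by
\be
K:=P_-+\si(1+C)^{-1}.
\label{K}\ee

\section{The duality in infinite volume}

\subsection{From quasi-particles to particles}

\noindent\textbf{Theorem 1.} \emph{Let $\om\in\Omega$.}

\emph{(i) The operator $K$ is well defined and self-adjoint. It has an orthonormal
eigenbasis $e_j$ with simple eigenvalues $(1+e^{-x_j})^{-1}$, where
$\sum_je^{-|x_j|}<\infty$. The $e_j$ span a core of $L$. For a suitable choice of their
phases, the matrix of $L$ in this basis is (\ref{Lax}), with some $p_j\in\bR$. We put
$\Psi(\om):=\{(x_j,p_j)\}$.}

\emph{(ii) For finite $\om$, the point $\Psi(\om)$ has the actions $\la_k$ and the angles
$y_k$ given by (\ref{theta}).}

\emph{(iii) One has $\Psi(T_{(s,t)}\om)=\{(x_j(t)-s,\dot x_j(t))\}$, where the $x_j(t)$
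solve Newton's equations $\ddot x_j=-\sum_{m\ne j}U'(x_j-x_m)$ for all $t\in\bR$. The
function $\tau(\om;s,t)$ is entire on $\bC^2$. For real $t$, its zeros in $s$ are simple
and form the set $\{x_j(t)\}+\ri\pi+2\pi\ri{\mathbb Z}$.}

\emph{(iv) For $\om'\in\Omega$, one has $\Psi(\om')=\Psi(\om)$ if and only if $\om'$ is a
flip of $\om$.}

\medskip\noindent
{\bf Proof.} \emph{Step 1: the constraint.} The matrix $A:=C\si$ is Hermitian, $LA$ is
bounded, and
\be
\ri[L,A]+\frac g2(\si A+A\si)=g\,cc^\dagger.
\label{LA}\ee
The Hermitian part of $C$ is $C_0:=(\si A+A\si)/2$, and
\be
\langle\alpha,C_0\alpha\rangle=g\sum_\pm\int_0^\infty e^{-gr}
\Big|\sum_{\si_k=\pm}\alpha_kc_ke^{\pm\ri\la_kr}\Big|^2dr .
\ee
The inner series converge absolutely and have distinct frequencies. If one of them
vanishes on a half-line, then its coefficients vanish, as one sees by taking mean values.
So $C_0$ is positive and injective. In particular, $1+C$ is invertible and
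$\|(1+C)^{-1}\|\le1$.

Put $G:=(\si+A)^{-1}=\si(1+C)^{-1}$. This operator is self-adjoint, and
\be
K-P_+=G-\si=-\si AG,\qquad K(1-K)=\tfrac12(\si G+G\si)-G^2=GC_0G.
\label{KP}\ee
Thus $K(1-K)$ is positive, injective and of trace class. Hence $K$ has an orthonormal
eigenbasis with eigenvalues $\kappa_j=(1+e^{-x_j})^{-1}$, and $\sum e^{-|x_j|}<\infty$. By
(\ref{KP}), $G$ preserves the domain of $L$. This domain contains the eigenvectors, because
\be
e_j=(\kappa_j-P_+)^{-1}(K-P_+)e_j.
\label{ej}\ee
Multiplying (\ref{LA}) by $G$ from both sides, we get
\be
[L,K]+\ri gK(1-K)=\ri g\,vv^\dagger,\qquad v:=Gc .
\label{constraint}\ee
On compression to an eigenspace of $K$ the commutator drops out. Since the right side has
rank one, the eigenvalues are simple, and we can choose the phases so that
$\langle e_j,v\rangle=\sqrt{\kappa_j(1-\kappa_j)}=1/(2\cosh(x_j/2))$. The off-diagonal
entries of (\ref{constraint}) now give (\ref{Lax}), with $p_j=\langle e_j,Le_j\rangle$.

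\emph{Step 2: finite configurations.} Let $\om$ be finite and $X:=K(1-K)^{-1}$. By
(\ref{K}),
\be
(1+C)^{-1}=P_+K+P_-(1-K),
\label{D}\ee
whence $C=(P_++P_-X)(P_-+P_+X)^{-1}$. Cramer's rule gives
$\det C_S=\det X_{I\triangle S}/\det X_I$. For $S=\{k\}$ the left side is
$e^{-\si_k\theta_k}$, so $\theta_k$ is the signed angle of the point $\Psi(\om)$. This
proves (ii), and also $\det C_S=W_\om(S)$. Consequently, every configuration obeying
(\ref{sum}) satisfies
\be
\tau(\om;s,t)=\det\big(1+e^{\si(s-tL)}C\big),
\label{Fred}\ee
and this is an entire function.

\emph{Step 3: the zeros.} Equation (\ref{D}) holds for all $\om\in\Omega$ and implies
\be
1+e^{s\si}C=e^{sP_+}(1-K+e^{-s}K)(1+C).
\label{fact}\ee
Let $K_s:=e^{-s}K(1-K+e^{-s}K)^{-1}$, whose eigenvalues are $(1+e^{s-x_j})^{-1}$. Then
$\partial_s\log\tau(\om;s,0)=\tr(P_+-K_s)$, and so
\be
u(s):=\partial_s^2\log\tau(\om;s,0)=\sum_j\frac1{4\cosh^2((s-x_j)/2)}.
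\label{u}\ee
This identity of meromorphic functions gives the description of the zeros at $t=0$. For
later use, differentiate (\ref{fact}) in $s$, multiply from the right by the inverse of
(\ref{fact}), and take diagonal entries. By Cramer's rule, the result is
\be
\frac{\tau(\om-\xi_k;s,0)}{\tau(\om;s,0)}=
\begin{cases}(K_s)_{kk}&\hbox{if }\si_k=+,\\ 1-(K_s)_{kk}&\hbox{if }\si_k=-.\end{cases}
\label{diag}\ee

\emph{Step 4: the core.} By (\ref{Omega}), $\sum_l|C_{kl}|=O(e^{-a_k/4})$. Hadamard's
inequality and $|\om_R|=O(R)$ therefore give $\log\tau(\om;s,0)=O(s^2)$ for real
$s\to\pm\infty$. Hence $u$ stays bounded along some sequences $s_\pm\to\pm\infty$.

Suppose that $\alpha\in\ell^2$ solves $\sum_mL_{jm}\alpha_m=\pm\ri\alpha_j$. Let $f$ equal
$1$ on $[s_-,s_+]$, vanish outside $[s_--1,s_++1]$, and be linear in between. Using
$\min(1,d)/\sinh(d/2)\le\mathrm{const}\cdot e^{-d/2}$, we find
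\be
\sum_jf(x_j)|\alpha_j|^2
=\frac12\Big|\sum_{j,m}(f(x_j)-f(x_m))\bar\alpha_jL_{jm}\alpha_m\Big|
\le\mathrm{const}\sum_\pm\Big(\sum_j|\alpha_j|e^{-|x_j-s_\pm|/2}\Big)^2 .
\ee
The vectors $(e^{-|x_j-s_\pm|/2})_j$ have squared norm at most $4u(s_\pm)$, so they tend
weakly to zero. Thus $\alpha=0$. This completes (i).

\emph{Step 5: the motion.} Apply Step 3 to $T_{(0,t)}\om$. Since the zeros are simple,
they form analytic branches $x_j(t)+\ri\pi$, locally in $t$. For the finite configurations
$\om_R$, claim (iii) follows from (ii). As $R\to\infty$, we have
$\tau(\om_R;\cdot)\to\tau(\om;\cdot)$ locally uniformly, so the branches converge together
with their derivatives. The forces converge too, because the force on particle $j$ is the
coefficient of $x-x_j$ in the Laurent expansion of $g^2u(x+\ri\pi)=-\sum_mU(x-x_m)$ at
$x_j$. Hence Newton's equations hold for $\om$.

Realize the truncation on $\ell^2(\om)$ by setting $c_k=0$ for $a_k>R$. Then $K$ and
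$L(K-P_+)$ converge in norm. By (\ref{ej}), $e_j$ and $Le_j$ converge, and so
$p_j=\dot x_j$. Moreover, Jensen's inequality, (\ref{KP}) and (\ref{ej}) give
\be
e^{|p_j|}\le\langle e_j,e^{|L|}e_j\rangle\le(1+e^{|x_j|})\,\|e^{|L|}A\|.
\ee
Therefore $|\dot x_j|\le|x_j|+\mathrm{const}$ on bounded time intervals, and every branch
exists for all times. A shift of $s$ translates the zeros. This proves (iii).

\emph{Step 6: the fibres.} By (\ref{unity}), a flip multiplies $\tau(\om;s,t)$ by the
exponential of an affine function. By (iii), it does not change $\Psi$. Conversely, let
$\Psi(\om')=\Psi(\om)$. The unitary map $e_j\mapsto e_j'$ intertwines $K$ with $K'$ and,
by the core property, $L$ with $L'$. So the two sets of $\la_k$ coincide, and the unitary
is diagonal in the corresponding bases. By (\ref{KP}), $P_+-P_+'$ is compact, which means
that only finitely many signs differ. After a flip we may assume that $\si'=\si$. Then
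(\ref{K}) gives $C'_{kk}=C_{kk}$, that is, $\theta'_k=\theta_k$. \emph{Q.E.D.}

\medskip\noindent
\textbf{Remark 1.} For finite $\om$, equation (\ref{constraint}) is the moment map
constraint of \cite{FK}, written for $K=X(1+X)^{-1}$. The inverse of $\Psi$ is also
explicit. Diagonalize the Lax matrix, write $\mathrm{diag}((1+e^{-x_j})^{-1})$ as a matrix
$K$ in its eigenbasis, and put $\si_k=+$ exactly when $K_{kk}>\frac12$. Then solve
(\ref{K}) for $C$, and read off $\theta_k=-\si_k\log C_{kk}$.

\subsection{The Gibbs state in the dual variables}

Fix a measurable function $w>0$ on $\bR$ which is bounded by a Gaussian. Let $\mu_\ell$ be
the probability measure on the disjoint union of all $N$-particle phase spaces that is
proportional to
\be
\prod_{k=1}^Nw(\la_k)\,\exp\Big(-2e^{-\ell}\sum_{j=1}^N\cosh x_j\Big)\,d^Nx\,d^Np .
\label{mul}\ee
For $w(\la)=e^{\alpha-\beta\la^2/2}$ the first factor is $e^{\alpha N-\beta H}$, and
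$\mu_\ell$ is the grand canonical Gibbs state between soft walls at $\pm\ell$. Other
choices of $w$ give the generalized Gibbs states.

Let $d\xi$ be Lebesgue measure on the two sheets of $E$. For an integrable density
$n(\la)$, let $\Lambda_n$ be the measure on finite configurations whose $N$-point part is
$\prod_kn(\la_k)d\xi_k/N!$. Define the $\si$-finite \emph{ideal gas measure}
\be
M_n:=\big(\Lambda_n\hbox{ on }\{a\le0\}\big)\otimes
\big(\hbox{Poisson law of intensity }n(\la)d\xi\hbox{ on }\{a>0\}\big).
\ee
It obeys the Mecke equation
\be
\int M_n(d\om)\sum_{\xi\in\om}F(\xi,\om-\xi)=\int n(\la)d\xi\int M_n(d\om)F(\xi,\om),
\qquad F\ge0.
\label{Mecke}\ee
Among probability measures, this equation characterizes the Poisson law
\cite[Theorem 4.1]{LP}. If $0<n\le w$, then $M_n$ is carried by $\Omega$, by the
Borel-Cantelli lemma along $R=2^m$.

\medskip\noindent
\textbf{Theorem 2.} \emph{The TBA equation
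\be
n=w\,e^{-\phi*n}
\label{TBA}\ee
has exactly one non-negative solution. For this solution, $Z:=\int dM_n/\tau$ is finite,
and we put $\nu:=M_n/(Z\tau)$. As $\ell\to\infty$, the point processes $\mu_\ell$ converge
in distribution to
\be
\mu:=\Psi_*\nu .
\ee
For every $f\in L^1(n\,d\la)$, the map $T_f$ preserves the restriction of $\nu$ to
flip-invariant events. In particular, $\Psi$ is an isomorphism from $(\Omega,\nu)$ modulo
flips onto the Gibbs state $\mu$, and it carries the free motion
$\theta_k\mapsto\theta_k+t\la_k$ to a $\mu$-preserving flow of solutions of Newton's
equations.}

\medskip\noindent
{\bf Proof.} We lift $\mu_\ell$ to the dual variables, and identify the limit by computing
the cost of inserting one quasi-particle.

\emph{Step 1: the lift.} For finite $\om$ put
\be
d^\pm(\la;\om):=\ell-\sum_{\si_k=\pm}\phi(\la-\la_k),\qquad
b^\pm(\xi;\om):=e^{\pm\theta-d^\pm(\la;\om)},\qquad b_k^\pm:=b^\pm(\xi_k;\om-\xi_k).
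\ee
Formula (\ref{minor}), applied to minors of sizes $1$, $N-1$ and $N$, shows that
$e^{-\ell}\tr X^{\pm1}=\sum_kb_k^\pm$. The change of variables (\ref{theta}) preserves
volume. Hence, by the finite duality and (\ref{unity}), $\mu_\ell=\Psi_*\nu_\ell$, where
\be
\nu_\ell:=\frac{B}{Z_\ell\,\tau}\,\Lambda_w,\qquad
B(\om):=\exp\Big(-\sum_k(b_k^++b_k^-)\Big).
\ee
The normalization $Z_\ell$ is finite, since $b_k^\pm\ge e^{\pm y_k-\ell}$. We denote the
expectation by $\bE_\ell$. The reflection $(\theta,\si)\mapsto(-\theta,-\si)$ preserves
$\nu_\ell$ and exchanges $d^+$ with $d^-$.

Adding a point increases $\tau$ and does not decrease any $b_k^\pm$. Therefore, for
$F\ge0$,
\be
\bE_\ell\sum_{\xi\in\om}F(\xi,\om-\xi)\le\int w(\la)d\xi\;
\bE_\ell\big[F(\xi,\om)\,e^{-b^+(\xi;\om)-b^-(\xi;\om)}\big].
\label{Camp}\ee
In particular, for $q>0$ and $R'\le\infty$,
\be
\bE_\ell\sum_{\pm\theta_k\le R'}(b_k^\pm)^q\le
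2\int w(\la)d\la\;\bE_\ell\int_0^{\exp(R'-d^\pm(\la;\om))}b^{q-1}e^{-b}db .
\label{bq}\ee

\emph{Step 2: compactness.} Call a random configuration \emph{dominated} if its
correlation functions obey
\be
\rho_m(\xi_1,\dots,\xi_m)\le\prod_iw(\la_i)\quad\forall m,\qquad
\rho_1(\xi)\le w(\la)e^{a}.
\label{dom}\ee
For $\nu_\ell$, the first bound follows by iterating (\ref{Camp}). The flip of a single
point preserves volume and $B$, changes its depth $a$ into $-a$, and multiplies $\tau$ by
$e^a$. So $\rho_1(\la,\theta,\si)=e^a\rho_1(\la,\theta,-\si)$, and $\nu_\ell$ is dominated.

A dominated configuration has a point of depth below $-R'$ with probability $O(e^{-R'})$.
On the complementary event, bound the square root of the sum (\ref{sum}) by the sum of the
square roots of its terms, and take expectations using (\ref{dom}). Since $e^{\phi/4}$ is
locally integrable and bounded at infinity, the sum (\ref{sum}) is tight, and the part
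involving a point of depth above $R$ tends to zero in probability. Fredholm determinants
are locally Lipschitz in the trace norm. So (\ref{Fred}) yields, locally uniformly in
$z\in\bC^2$,
\be
\tau(\om;z)\hbox{ is tight},\qquad
\tau(\om;z)-\tau(\om_R;z)\to0\hbox{ in probability as }R\to\infty .
\label{tail}\ee
Both statements are uniform over all dominated configurations, and they remain true when
a fixed point $\xi$ is added.

The law of $\om\cap\{|a|\le R\}$ under $\nu_\ell$ has density at most $1$ with respect to
the finite measure $\Lambda_w$ on that region. By weak-$*$ compactness and a diagonal
argument, every sequence $\ell\to\infty$ has a subsequence along which
$\bE_\ell F\to\bE F$ for all bounded measurable $F$ depending on some $\om_R$ only. Here
$\bE$ refers to a dominated law $\tilde\nu$. The convergence extends to bounded $F$ such
that $F(\om)-F(\om_R)\to0$ in probability, uniformly over dominated configurations. We
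must show that $\tilde\nu=\nu$.

We shall need the bound
\be
\bE\big[\tau\,\1\{\om_0=\emptyset\}\big]<\infty.
\label{finite}\ee
To see it, let $\bE_\ell'$ refer to the probability measure proportional to
$\1\{\om_0=\emptyset\}B\Lambda_w$. This measure is dominated as well, and
$\bE_\ell[\tau\1\{\om_0=\emptyset\}]\le1/\bE_\ell'[1/\tau]$. By (\ref{tail}), the right
side is bounded in $\ell$. Pass to the limit with $\min(\tau(\om_R),R)$ in place of $\tau$
on the left, and let $R\to\infty$.

\emph{Step 3: the walls recede.} We claim that, as $\ell\to\infty$,
\be
d^\pm(\la;\om)\to+\infty\quad\hbox{in measure with respect to }\nu_\ell\otimes w\,d\la .
\label{recede}\ee
By the reflection symmetry, it is enough to treat $d^+$. Consider the rational function
\be
r(\zeta):=e^{-\ell/2}\prod_{\si_k=+}\frac{\zeta-\la_k+\ri g}{\zeta-\la_k}
=e^{-\ell/2}+\sum_{\si_k=+}\frac{\epsilon_k}{\zeta-\la_k}.
\ee
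We have $|r(\la)|^2=e^{-d^+(\la;\om)}$ for real $\la$, and
$|\epsilon_k|^2=g^2b_k^+e^{-a_k}$. Thus $Q:=\sum|\epsilon_k|^{1/2}$ is at most
$\sqrt g\sum_k((b_k^+)^{1/2}+e^{-a_k/2})$. By (\ref{bq}) and (\ref{dom}), $\bE_\ell Q$ is
bounded.

Fix $0<\delta<g/2$. On the line $\Im\zeta=-g/2$ we have $|r|=e^{-\ell/2}$ exactly, and on
the line $\Im\zeta=-\delta/2$ we have $|r|\le1+2Q^2/\delta$. By the three lines theorem,
$\sup_\la|r(\la-\ri\delta)|\to0$ in probability. On the other hand,
$|x^{-1}-(x-\ri\delta)^{-1}|\le\delta^{1/2}|x|^{-3/2}$ implies
\be
\int w(\la)\,|r(\la)-r(\la-\ri\delta)|^{1/2}d\la\le\mathrm{const}\cdot\delta^{1/4}Q.
\ee
Letting first $\ell\to\infty$ and then $\delta\to0$ proves (\ref{recede}).

\emph{Step 4: insertion of a quasi-particle.} A new point changes the wall energy of the
distant points of the same sign. We compensate by moving those points inwards. For
$\xi=(\la,\theta,\si)$ and $R>0$, define the strip
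\be
\Gamma_R(\la,\si):=\{\xi'\in E\,\vert\,\si'=\si,\ R<a'\le R+\phi(\la-\la')\}.
\ee
If $\om$ avoids $\Gamma_R$, let $\om'$ be obtained by decreasing $a_k$ by
$\phi(\la-\la_k)$ for all points with $\si_k=\si$ and $a_k>R$. The map $\om\mapsto\om'$
carries $\1\{\om\cap\Gamma_R=\emptyset\}\Lambda_w$ to $\Lambda_w$.

Let $F(\xi,\om)$ be bounded, vanish for $|\theta|>R_0$, and depend on $\om$ only through
$\om_{R_0}$. For $R>R_0$ we then have the exact identity
\be
\bE_\ell\sum_{\xi\in\om}F(\xi,\om-\xi)=\int w(\la)d\xi\;\bE_\ell\Big[
\1\{\om\cap\Gamma_R=\emptyset\}F(\xi,\om)\,
\frac{\tau(\om)}{\tau(\om'+\xi)}\,\frac{B(\om'+\xi)}{B(\om)}\Big].
\label{exact}\ee
Take $\si=+$, the other case being symmetric. For a moved point, $b_k^+$ is unchanged and
$b_k^-$ is multiplied by $e^{\phi(\la-\la_k)}$. For the other points it is the other way
round. Put $b_k^*:=b_k^-$ for the moved points and $b_k^*:=b_k^+$ for the rest. Then
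\be
\log\frac{B(\om)}{B(\om'+\xi)}=b^+(\xi;\om)+b^-(\xi;\om)
+g^2\sum_k\frac{b_k^*}{(\la-\la_k)^2}.
\label{Bratio}\ee
In particular, both ratios in (\ref{exact}) are at most $1$.

We show that (\ref{Bratio}) tends to zero in measure as $\ell\to\infty$. For the first two
terms this is (\ref{recede}). Let $R'>R$. Outside an event of probability $O(e^{-R'})$,
all unmoved points have $\theta_k\le R'$, while the moved ones always have
$-\theta_k\le R'$. By (\ref{recede}), the right side of (\ref{bq}) tends to zero for finite
$R'$. Hence $\sum(b_k^*)^{1/4}\to0$ in probability. This sum does not depend on $\la$, and
a constant multiple of it bounds the integral against $w\,d\la$ of the fourth root of the
last term of (\ref{Bratio}).

Next, $\om'$ is dominated if we declare it empty when $\om$ meets $\Gamma_R$, and
otherwise $\om'_R=\om_R$. By (\ref{tail}), replacing $\tau(\om'+\xi)$ by $\tau(\om+\xi)$ in
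(\ref{exact}) causes an error that tends to zero as $R\to\infty$, uniformly in $\ell$. We
may now let $\ell\to\infty$ along our subsequence. Indeed, the sum on the left is local and
bounded in $L^2$. On the right, Step 2 applies by (\ref{tail}) and because $\Gamma_R$ has
finite $w\,d\xi$-measure. The outcome is
\be
\bE\sum_{\xi\in\om}F(\xi,\om-\xi)=\lim_{R\to\infty}\int w(\la)d\xi\;\bE\Big[
\1\{\om\cap\Gamma_R=\emptyset\}F(\xi,\om)\frac{\tau(\om)}{\tau(\om+\xi)}\Big].
\label{limit}\ee

\emph{Step 5: identification of the limit.} Consider the frequencies of empty strips,
\be
q_m(\la,\si;\om):=\frac1m\sum_{R=m+1}^{2m}\1\{\om\cap\Gamma_R(\la,\si)=\emptyset\}.
\ee
By weak compactness in $L^2$ and Mazur's lemma, there are finite convex combinations
$\tilde q_m$ of $q_m,q_{m+1},\dots$ that converge almost everywhere with respect to
$\tilde\nu\otimes d\la$, for both signs. Put
$n_\si(\la;\om):=w(\la)\limsup_m\tilde q_m$. This function is unaffected by changing
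finitely many points of $\om$. By (\ref{limit}),
\be
\bE\sum_{\xi\in\om}F(\xi,\om-\xi)=\int d\xi\;
\bE\Big[n_\si(\la;\om)F(\xi,\om)\frac{\tau(\om)}{\tau(\om+\xi)}\Big].
\label{GNZ}\ee
A monotone class argument extends this to all measurable $F\ge0$. Replacing $F$ by
$F\tau(\om+\xi)$, we see that $M:=\tau\tilde\nu$ obeys (\ref{Mecke}) with the random
intensity $n_\si(\la;\om)$.

Let $M^0$ be the restriction of $M$ to $\{\om_0=\emptyset\}$, which is finite by
(\ref{finite}). Removing the points of $\om_0$ one at a time by the Mecke equation, we
obtain
\be
\int F\,dM=\int M^0(d\om)\int_{\eta\subset\{a\le0\}}
\Lambda_{n(\cdot;\om)}(d\eta)\,F(\om+\eta).
\label{MM0}\ee
In particular, $M^0\neq0$. Normalize $M^0$ and condition it on the value of the pair
$(n_+,n_-)\in L^1(\bR)^2$. Since adding a point does not change this pair, the conditional
laws obey the Mecke equation on $\{a>0\}$. So they are Poisson laws of intensity
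$n_\si(\la)d\xi$. Under such a law, the indicators in $q_m$ form a stationary ergodic
sequence with mean $e^{-(\phi*n_\si)(\la)}$. The definition of $n_\si$ now gives
$n_\si=we^{-\phi*n_\si}$ almost everywhere. Thus (\ref{TBA}) has a solution.

If $n$ and $n'$ are two solutions, then $0<n,n'\le w$ and
\be
0\le\int(n-n')(\log n-\log n')=-\int(n-n')\,\phi*(n-n')\le0,
\ee
so $n=n'$. Consequently $n_\pm(\cdot;\om)=n$ for $M^0$-almost every $\om$, and (\ref{MM0})
says that $M$ is a finite positive multiple of $M_n$. Hence $Z<\infty$ and
$\tilde\nu=\nu$.

The limit does not depend on the subsequence. By (\ref{tail}), the random entire function
$\tau(\om;\cdot)$ under $\nu_\ell$ converges in distribution to the one under $\nu$. Simple
zeros and their velocities depend continuously on the function. So Theorem 1(iii) gives
$\mu_\ell\to\Psi_*\nu$.

\emph{Step 6: invariance.} On a region of finite intensity $V$, the measure $\Lambda_n$ is
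$e^V$ times the Poisson law. Hence $T_f$ multiplies the factor of $M_n$ on the sheet
$\si=\pm$ by $e^{\pm\int nf}$, and so it preserves $M_n$.

A flip transforms the points of $S$ by a volume preserving involution, and the remaining
points by $T_f$ with $f=\sum_{k\in S}\si_k\phi(\cdot-\la_k)$. The iterated Mecke equation
therefore gives, for $F\ge0$,
\be
\int M_n(d\om)\sum_SF(\om,\om^S)=\int M_n(d\om)\sum_SF(\om^S,\om).
\ee
Let $O\ge0$ be flip-invariant, and take
$F(\om,\om')=O(T_f\om)/(\tau(\om)\tau(T_f\om'))$. By (\ref{unity}), the left side is
$Z\int O\circ T_f\,d\nu$, and the right side is
$\int(O/\tau)\circ T_f\,dM_n=Z\int O\,d\nu$.

Finally, by Theorem 1(iv), the fibres of the Borel map $\Psi$ are the countable flip
classes. So the flip-invariant Borel sets are the preimages of Borel sets, and the last
assertion follows from Theorem 1(iii). \emph{Q.E.D.}

\medskip\noindent
\textbf{Remark 2.} The existence of equilibrium dynamics for infinite systems is a
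classical subject, see e.g.\ \cite{MPP}. The flow of Theorem 2 is the natural one. Indeed,
Step 5 gives convergence of $\tau$ as a function of both $s$ and $t$. So its trajectories
are the limit in distribution of the trajectories of (\ref{H}) with initial law $\mu_\ell$.

\section{The equilibrium dynamics}

From now on, $\bE$ refers to $\nu$, and we identify flip-invariant functions with functions
on the probability space of $\mu$. By Theorems 1 and 2, the infinite Lax matrix is
$\mu$-almost surely essentially self-adjoint, with simple pure point spectrum $\{\la_k\}$.
Let $\psi_k(j,t)$ be its normalized eigenvectors at time $t$. Then
\be
F_k(s,t):=\sum_j\frac{|\psi_k(j,t)|^2}{1+e^{s-x_j(t)}}
\ee
measures the weight of quasi-particle $k$ to the right of the point $s$. Define $\gamma_0$
and $\gamma_1$ in $L^2(n\,d\la)$ by the dressing equations
\be
\gamma_0+\phi*(n\gamma_0)=1,\qquad \gamma_1+\phi*(n\gamma_1)=\la .
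\label{dress}\ee
They are uniquely solvable, since $\gamma\mapsto\phi*(n\gamma)$ is a bounded positive
operator on this space.

\medskip\noindent
\textbf{Theorem 3.} \emph{For every $z=(s,t)\ne0$, the space-time translation $T_z$ is a
Kolmogorov automorphism of $\mu$. Moreover, $\gamma_0>0$, and almost surely, for all $k$,
\be
\lim_{r\to\pm\infty}\frac1r\log\frac{F_k(rs,rt)}{1-F_k(rs,rt)}
=t\gamma_1(\la_k)-s\gamma_0(\la_k).
\label{LLN}\ee}

\noindent
{\bf Proof.} The idea is that an added quasi-particle escapes to infinity, either in the
future or in the past, and leaves no trace behind.

\emph{Step 1: a test quasi-particle.} Put $\phi_\la:=\phi(\la-\cdot)$ and
$Y(S):=\sum_{k\in S}\si_k\phi_\la(\la_k)$. Let $\langle\cdot\rangle_\om$ be the average over
$S$ with the weights $W_\om(S)/\tau(\om)$, and define
\be
\eta_\si(\la;\om):=-\si\log\langle e^{-\si Y}\rangle_\om
=\si\log\frac{\tau(\om)}{\tau(T_{\si\phi_\la}\om)},
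\label{eta}\ee
\be
h_\si(z,\la;\om):=t\la-s+\eta_\si(\la;T_z\om)-\eta_\si(\la;\om).
\ee
Separating in $\tau(\om+\xi)$ the sets that contain $\xi$, we obtain
\be
\frac{\tau(\om+\xi;z)}{\tau(\om;z)}
=1+\exp\big(-\si[\theta+\eta_\si(\la;\om)+h_\si(z,\la;\om)]\big).
\label{probe}\ee
Jensen's inequality gives $\eta_+\le\langle Y\rangle\le\eta_-$. Evaluate the left side of
(\ref{probe}) at $z=0$ as a Schur complement in (\ref{Fred}). Since $\|(1+C)^{-1}\|\le1$,
this gives $e^{-\si\eta_\si}\le1+\sum_ke^{-a_k+\phi_\la(\la_k)}$. Together, these
inequalities yield
\be
\exp|\eta_\si(\la;T_z\om)|\le1+\sum_ke^{|s|+|t\la_k|-a_k+\phi_\la(\la_k)} .
\ee
Take fourth roots and use (\ref{dom}). It follows that the supremum of
$|\eta_\si(\la;T_z\om)|$ over any bounded set of $z$ has finite expectation, bounded
uniformly in $\la$.

Flipping a set $S$ decreases each of $\eta_+$, $\eta_-$ and $\langle Y\rangle$ by $Y(S)$.
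Hence their differences are flip-invariant, and so are $h_\pm$. Thus $h_\pm$ are integrable
additive cocycles over the $\mu$-preserving action $T_z$, and they differ by the coboundary
of an integrable function. By Birkhoff's theorem, the limit
\be
\bar h_z(\la;\om):=\lim_{r\to\pm\infty}r^{-1}h_\si(rz,\la;\om)
\ee
exists almost surely, and it is the same for both $\si$ and both directions. By
(\ref{eta}), $h_-(z,\la;T_{\phi_\la}\om)=h_+(z,\la;\om)$. So, by Theorem 2, $h_+$ and $h_-$
have the same law. Denote their mean by $m_z(\la)$.

\emph{Step 2: the mean.} The probability that $k\in S$ under
$\langle\cdot\rangle_{T_z\om}$ is $\pi_k(z):=1-\tau(\om-\xi_k;z)/\tau(\om;z)$. Put
\be
J(h):=\int_\bR\frac{db}{(1+e^{-b})(1+e^{b+h})}=\frac h{e^h-1},
\ee
so that $J(h)\le1+|h|$ and $J(h)-J(-h)=-h$. Suppose that $\int(1+|\la|)|f|n<\infty$. Apply
(\ref{GNZ}) and (\ref{probe}), and integrate over $\theta$ first. This gives the absolutely
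convergent identity
\be
\bE\sum_k\si_kf(\la_k)\pi_k(z)=\int fn\;\bE[J(h_+)-J(-h_-)]\,d\la=-\int f\,n\,m_z\,d\la .
\label{current}\ee
For $f=\phi_\la$, the left side is $\bE\langle Y\rangle_{T_z\om}$. The mean of the
flip-invariant function $\langle Y\rangle-\eta_+$ is not changed by $T_z$. Therefore
\be
m_z=t\la-s-\phi*(nm_z),\qquad\hbox{that is,}\qquad m_z=t\gamma_1-s\gamma_0 .
\label{m}\ee

We claim that $m_z\ne0$ almost everywhere if $t\ne0$. The function
\be
\Phi(\zeta):=t-2\int(nm_z)(\la)
\Big[\frac{\zeta-\la}{(\zeta-\la)^2+g^2}-\frac1{\zeta-\la}\Big]d\la
\ee
is holomorphic for $0<\Im\zeta<g$, and it tends to $t$ at the ends of the line
$\Im\zeta=g/2$. Since $nm_z\in L^2(\bR)$, equation (\ref{m}) shows that $m_z$ is locally
absolutely continuous, and that $\Phi$ has the non-tangential boundary values
$m_z'-2\pi\ri\,nm_z$ almost everywhere on $\bR$. These vanish at almost every point of
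$\{m_z=0\}$. By the Luzin-Privalov theorem \cite{Ko}, a non-zero holomorphic function
cannot have zero non-tangential limits on a set of positive measure. This proves the claim.

\emph{Step 3: a criterion.} We show that $T:=T_z$ is a Kolmogorov automorphism whenever
$\bar h_z(\la;\om)\ne0$ for almost all $(\la,\om)$. We use two facts from the theory of
Pinsker, Rokhlin and Sinai \cite[Ch.~18]{Gl}. The forward and backward tail fields of a
finite partition agree up to null sets. If they are trivial for every member of an
increasing generating sequence of finite partitions, then $T$ is a Kolmogorov automorphism.

Consider the countably many flip-invariant functions
\be
O(\om):=\log\frac{\tau(\om;z_1+z_2)\,\tau(\om;0)}{\tau(\om;z_1)\,\tau(\om;z_2)},
\qquad z_1,z_2\in{\mathbb Q}^2 .
\ee
They determine $\log\tau$ up to an affine function, and hence they determine $\Psi(\om)$.
By Fubini's theorem, $\sum_{r\ge1}\nu(|O-c|\le r^{-2})<\infty$ for Lebesgue almost every
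$c$. For each $O$, choose a countable dense set of such $c$. The events $\{O>c\}$ then
generate the whole field. Let $\mathcal P$ be the partition generated by finitely many of
them. By the Borel-Cantelli lemma, almost surely $|O(T^r\om)-c|>r^{-2}$ for all large
integers $|r|$, for each of these events.

For fixed $z'$, we have $h_\si(rz+z',\la;\om)=r\bar h_z+o(r)$ almost surely. By
(\ref{probe}), $O(T^r(\om+\xi))-O(T^r\om)$ therefore decays exponentially in the direction
in which $\si r\bar h_z\to+\infty$. In that direction, $T^r\om$ and $T^r(\om+\xi)$
eventually lie in the same element of $\mathcal P$.

Let $D$ be a tail event of $\mathcal P$. It has a forward and a backward version, which
differ by a null set. By (\ref{Mecke}), $\om+\xi$ avoids this null set for almost all
$(\xi,\om)$. Using the version that suits the direction, we get
$\1_D(\om+\xi)=\1_D(\om)$ almost everywhere. The iterated Mecke equation now gives
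$\1_D(\om)=\1_D(\om\setminus\om_R)$ almost everywhere for $M_n$, for each $R$. So $D$ is a
tail event of a Poisson process, and it is trivial by Kolmogorov's zero-one law.

\emph{Step 4: conclusion.} Comparing (\ref{diag}), applied to $T_{(0,t)}\om$, with
(\ref{probe}), we find for either sign $\si_k$ that
\be
\log\frac{F_k(z)}{1-F_k(z)}
=\theta_k+\eta_{\si_k}(\la_k;\om-\xi_k)+h_{\si_k}(z,\la_k;\om-\xi_k).
\label{logit}\ee
The left side decreases strictly in $s$. Applying this to $\om+\xi$, we see that
$h_\si((1,0),\la;\om)<0$. Hence $\gamma_0=-m_{(1,0)}>0$, and $\bar h_{(s,0)}\ne0$ almost
surely for $s\ne0$. By Step 3, the space translations are Kolmogorov automorphisms, and in
particular they are ergodic.

For general $z$ and for $z'=(1,0)$, the cocycle identity gives
\be
h_\si(rz,\la;T_{z'}\om)-h_\si(rz,\la;\om)
=h_\si(z',\la;T_{rz}\om)-h_\si(z',\la;\om)=o(r).
\ee
So $\bar h_z$ is invariant under $T_{z'}$, and it equals the constant $m_z(\la)$. For
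$t\ne0$, Steps 2 and 3 now give the Kolmogorov property. Finally, by (\ref{GNZ}), a
statement valid for almost all $(\xi,\om)$ holds almost surely for all the pairs
$(\xi_k,\om-\xi_k)$. Thus (\ref{logit}) and (\ref{m}) imply (\ref{LLN}). \emph{Q.E.D.}

\medskip
Let us list what these theorems say about the gas.

\begin{enumerate}
\item At every temperature and fugacity, the time evolution is ergodic and mixing of all
orders. Every state that is absolutely continuous with respect to $\mu$ returns to $\mu$
as $t\to\pm\infty$. The conservation laws are no obstacle, since the spatial averages of
integrable observables are almost surely constant.

\item All Lax eigenvectors are exponentially localized. By (\ref{LLN}) with $z=(1,0)$,
\be
\sum_{|x_j|>r}|\psi_k(j,0)|^2\le e^{-(\gamma_0(\la_k)+o(1))r}\qquad(r\to\infty).
\ee

\item Apply (\ref{LLN}) to $z=(s,1)$ for all rational $s$. It follows that the measure
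$\sum_j|\psi_k(j,t)|^2\delta_{x_j(t)/t}$ converges almost surely, as $t\to\infty$, to the
point mass at
\be
v^{\mathrm{eff}}(\la_k):=\gamma_1(\la_k)/\gamma_0(\la_k).
\ee
This is the effective velocity predicted by generalized hydrodynamics \cite{Sp}. Unlike
the Toda result of \cite{A2}, our statement comes without an error estimate.

\item Take $f=1$ and $z=(s,0)$ in (\ref{current}). The left side is
$\bE\,\partial_s\log\tau(\om;s,0)$, so by (\ref{u}) the particle density is
$\int n\gamma_0\,d\la>0$. Every positive $n$ bounded by a Gaussian occurs in Theorem 2,
namely for $w=ne^{\phi*n}$.
\end{enumerate}

In summary, the duality of \cite{R,FK} survives the thermodynamic limit, once the angles
are measured relative to an observer and the resulting flip freedom is divided out. In the
dual variables both the motion and the equilibrium states are those of an ideal gas.

We have not decided whether the flow is Bernoulli. It would also be interesting to treat
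the hyperbolic Ruijsenaars-Schneider gas, whose dual Lax matrix is again of Cauchy type.

\end{document}
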